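\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{example}[thm]{Example}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Vs}{V^{\rm ss}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\sG}{\mathsf{\Gamma}}
\newcommand{\sP}{\mathsf{\Pi}}

\title{Gauged Linear Sigma Model in All Phases. The Virtual Cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

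\begin{document}

\begin{abstract}
We construct the virtual cycle of the gauged Witten equation for K\"ahler targets in every phase, and prove the splitting axioms of a cohomological field theory on the vanishing cohomology of the superpotential. The superpotential may be degenerate, the quotient may be an orbifold, and the target may contain holomorphic spheres. The cycle comes from a single smooth chart and lifts to the complex bordism of derived orbifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Witten's {\bf gauged linear sigma model (GLSM)} \cite{Wit1} is a two-dimensional gauge theory which depends on a level of a moment map. The regular levels fall into chambers, called phases. Depending on the phase, the theory describes a sigma model, a Landau--Ginzburg orbifold, or a mixture of the two. The model is mainly used to compare these, so one wants a mathematical theory which treats all phases alike.

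Tian and Xu \cite{TX1,TX2} built a theory on the moduli space of the {\bf gauged Witten equation} in the {\bf geometric phase}. Their main theorem \cite[Theorem 1.1]{TX2} gives a rational virtual class satisfying the splitting axioms of a {\bf cohomological field theory (CohFT)}. Besides conditions at infinity, it assumes that
\begin{enumerate}
\item[(i)] the superpotential is Morse--Bott on the semistable locus;
\item[(ii)] the R-symmetry acts on the critical locus through the gauge group;
\item[(iii)] the gauge group is connected and acts freely on the zero level;
\item[(iv)] the target is symplectically aspherical.
\end{enumerate}
These conditions exclude Landau--Ginzburg and hybrid phases. The first one is what makes their equation Fredholm at broad markings. In this paper we remove all four.

\subsection{The main theorem}

A {\bf GLSM space} consists of a K\"ahler manifold $V$, a holomorphic Hamiltonian action of a reductive group $\hat G$, a surjective character $\chi$ of $\hat G$, and a holomorphic function $W$ with $W(gx)=\chi(g)W(x)$. The gauge group is $G=\ker\chi$, and $0$ is a regular value of its moment map $\mu$. Our only hypothesis concerns the geometry at infinity (Hypothesis \ref{hyp}). It follows from the hypotheses of \cite{TX2}, and it is automatic when $V$ is compact. For a linear action it is equivalent to the compactness of the {\bf classical vacuum}
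\[
X=\Crit W\subset Y:=[\Vs/G],\qquad \Vs=G\cdot\mu^{-1}(0).
\]
Here $Y$ is an orbifold, and $X$ may be singular or nonreduced.

Let $IY$ be the inertia orbifold and let $IX\subset IY$ be the preimage of $X$. The state space is the vanishing cohomology
\[
\mc H=\varinjlim_{U\supset IX}H^*\big(U,\,U\cap\{\re W>0\};\mb Q\big).
\]
Its dual $\mc H_*$ carries an intersection form $\eta$. A {\bf decorated graph} $\sG$ is a stable graph $\Gamma$ with an equivariant curve class at each vertex and a component of $IY$ at each half-edge. Let $\M_\Gamma=\prod_v\M_{g_v,n_v}$. Let $\M_\sG$ be the moduli space of stable solutions of type $\sG$, with solitons and sphere bubbles, of the gauged Witten equation
\[
\db_Au+\nabla W(u)=0,\qquad *F_A+\mu(u)=0 .
\]

\begin{thm}[Main Theorem]\label{main}
Consider any GLSM space satisfying Hypothesis \ref{hyp}. For each decorated graph $\sG$ with $n$ tails, $\M_\sG$ is compact and has a virtual class
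\[
[\M_\sG]^\vir\in\mc H_*^{\otimes n}\otimes H_*(\M_\Gamma;\mb Q)
\]
with the following properties.
\begin{enumerate}
\item {\bf (Dimension)} If $\sG$ is connected, of genus $g$ and total class $\beta$, the degree is
\[
(2-2g)\dim_{\mb C}Y+2\langle c_1^{\hat G}(TV),\beta\rangle-2\sum_{a=1}^n{\rm age}_a+\dim_{\mb R}\M_\Gamma .
\]
\item {\bf (Disconnected Graphs)} $[\M_{\sG_1\sqcup\sG_2}]^\vir=[\M_{\sG_1}]^\vir\otimes[\M_{\sG_2}]^\vir$.
\item {\bf (Cutting Edge)} Let $\Pi$ be a stable graph with an edge whose contraction gives $\Gamma$, and let $\iota:\M_\Pi\to\M_\Gamma$ be the gluing map. Then
\[
\iota^![\M_\sG]^\vir=\sum_\sP[\M_\sP]^\vir ,
\]
where $\sP$ runs over the decorations of $\Pi$ which contract to $\sG$.
\item {\bf (Composition)} If $\tilde\sP$ is obtained by replacing an edge of $\sP$ with two tails, then $[\M_\sP]^\vir=({\rm id}\otimes\eta)[\M_{\tilde\sP}]^\vir$.
\item {\bf (Concavity)} Suppose that all holomorphic sections near $\M_\sG$ belong to $\M_\sG$, and that they form a smooth orbifold with obstruction bundle ${\rm Ob}$. Then $[\M_\sG]^\vir$ is the pushforward of $k_\sG\, e({\rm Ob})\cap[\M_\sG]$, where $k_\sG$ is the product of the orders of the monodromies at all half-edges.
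\end{enumerate}
Moreover, the class is the image of a canonical class in the complex bordism of derived orbifolds, and {\rm (1), (2), (4)} hold in bordism.
\end{thm}

In the geometric phase we recover the four assertions of \cite[Theorem 1.1]{TX2} for stable graphs, now for the class of one smooth stably complex global Kuranishi chart (Corollary \ref{geom}). Such charts are the input for the integral, bordism and $K$-theoretic invariants of \cite{BX,AB,AMS}.

Two things are not proved here. We do not compare our class with the one defined by the atlas of \cite{TX2}, or with the algebraic classes mentioned below. We also prove (3) only in rational homology; in generalized homology it needs corrections already in Gromov--Witten theory \cite{AMS}.

\subsection{Earlier work and the method}

For finite $G$ and linear $V$, broad insertions were first treated by Fan--Jarvis--Ruan \cite{FJR1}, who perturbed $W$. Algebraic constructions in that case are due to Polishchuk--Vaintrob \cite{PV} and Kiem--Li \cite{KL2}. For general linear models there are the algebraic theories of Fan--Jarvis--Ruan \cite{FJR2}, Ciocan-Fontanine et al.\ \cite{CFGKS}, and Favero--Kim \cite{FK}. The last of these is the closest earlier result. It gives a CohFT with broad insertions and complex coefficients when $V$ is a vector space and $W$ is a polynomial. An algebraic approach through vanishing cycles is pursued by Khan--Kinjo--Park--Safronov (see \cite{KKPS}). Theorem \ref{main} needs no algebraic structure on $V$ or $W$, and it concerns the gauged Witten equation itself. We are not aware of an earlier bordism lift for general linear models either.

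Our method keeps $W$ out of the Fredholm problem. We thicken the Cauchy--Riemann equation by a finite-dimensional space $E$, with no constraint at the markings. On the thickening, $dW$ gives a linear form $\sigma$ on $E$, and the residue theorem gives $\sigma(e)=\sum_aW(\ev_a)$. We then impose $e=\sigma^*$. On the solution set one has $\sum_a W(\ev_a)=|\sigma|^2$, so it is compact modulo the region where this sum is positive.

Finite-dimensional reductions of this kind go back to Witten \cite{Wit2}. The form $\sigma$ is the cosection of \cite{KL1,CLL}, and the residue identity underlies \cite{PV,KL2,FK}. We use framed curves as in the global charts of \cite{AMS,HS}, and holomorphic gluing as in \cite{RRS}. The link with vortices is a Hitchin--Kobayashi correspondence. It extends those of Mundet \cite{Mun} for closed curves and of Venugopalan \cite{Ven} for affine targets with free quotient. An extension to other targets, with sphere bubbles, was suggested in \cite{Ven}.

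\subsection{Outline}

Sections \ref{s2} and \ref{s3} describe the domains and the equation. Sections \ref{s4} and \ref{s5} identify solutions with holomorphic objects and prove compactness. Section \ref{s6} introduces the charts, and Section \ref{s7} states the main theorem in terms of them. The construction occupies Sections \ref{s8} and \ref{s9}. Section \ref{s10} proves the properties.

\section{Local Models of Curves with Bundles}\label{s2}

Let $\hat K$ be a compact Lie group, possibly disconnected, with complexification $\hat G$. Let $\chi:\hat G\to\mb C^*$ be a surjective character, and put $G=\ker\chi$ and $K=G\cap\hat K$. Fix an invariant inner product and write $\hat{\mf k}=\mf k\oplus\mf r$ orthogonally. The subgroup $\exp(\mf r\otimes\mb C)$ is central; it is the R-symmetry. Fix $\zeta\in\exp\mf r$ with $\chi(\zeta)=-1$.

\subsection{Twisted curves}

We use balanced twisted nodal curves \cite{AGV} with $2g-2+n>0$. Near a node, a family of such curves has the form $\{xy=t\}/\mb Z_k$. A {\it bubble tree} is a maximal connected unmarked subcurve of genus zero which meets the rest of the curve in one point, its {\it root}. Contracting the bubble trees gives the {\it core}. The markings and nodes of the core are its {\it ends}.

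Let $\omega_\st$ be the pullback of the log-canonical bundle of the stabilization. It descends to the log-canonical bundle of the core. The natural map $\omega_\st\to\omega_{\log}$ vanishes on bubble trees and is an isomorphism elsewhere.

Let $\mf B_{g,n}$ be the stack of triples $(\mc C,\mc P,\varkappa)$, where
\begin{itemize}
\item $\mc C$ is a twisted curve with a section of each marking gerbe;
\item $\mc P$ is a holomorphic $\hat G$-bundle which is trivial on bubble trees, and on whose fibres the local groups of $\mc C$ act faithfully;
\item $\varkappa:\mc P(\chi)\to\omega_\st$ is an isomorphism.
\end{itemize}
For $\hat G=G_0\times\mb C^*$ and $\chi(g,t)=t^r$, a triple without bubble trees is an $r$-spin curve with a $G_0$-bundle.

This is an Artin stack, locally of finite type, with separated diagonal and affine stabilizers (cf.\ \cite{FJR2}). The stack of twisted curves is smooth \cite{Ols} and $H^2(\mc C,\mc P(\mf g))=0$. Hence $\mf B_{g,n}$ is smooth of dimension
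\begin{equation}\label{dimB}
3g-3+n-{\rm ind}\,\mc P(\mf g),\qquad {\rm ind}=h^0-h^1 .
\end{equation}
We always take its charts to be smooth over the stack of bundles on a versal family of curves.

\subsection{Sections}

A {\it smooth family} is locally the pullback of a holomorphic family by a smooth map. Consider a smooth family of twisted curves $\mc C_b$ with holomorphic fibre bundles associated to principal bundles. Let $\nu_e$ be a $(0,1)$-form on the curves with values in vertical vector fields. Assume that it depends smoothly on $b$ and linearly on a vector $e$ in a Banach space, and that it vanishes near the nodes and markings. Consider the equation
\begin{equation}\label{thick}
\db u+\nu_e(u)=0
\end{equation}
for $(b,e,u)$, where $u$ is a section over $\mc C_b$. Write $F_u$ for the pullback of the vertical tangent bundle. The following is the holomorphic gluing method of \cite{RRS}.

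\begin{lemma}\label{sections}
Near a solution $(b_0,0,u_0)$, the solutions of \eqref{thick}, with the $C^0$ topology, form the zero set of a smooth map of Banach manifolds. Its derivative in the direction of the sections has kernel $H^0(F_{u_0})$ and cokernel $H^1(F_{u_0})$. If $e$ ranges over a finite-dimensional space, the locus where the total derivative is onto has a canonical smooth structure.
\end{lemma}

\begin{proof}
Cut the curves along circles into a fixed compact surface $\Sigma$ and small neighborhoods of the nodes and markings of $\mc C_{b_0}$, on which $\nu=0$. On such a neighborhood, trivialize the bundle and linearize the local group near the value of $u_0$. A solution is then an equivariant holomorphic map to a vector space.

On a neck $\{xy=t(b),\ |x|,|y|\le1\}$ such a map is uniquely of the form $c+p(x)+q(y)$ with $p(0)=q(0)=0$, whether or not $t=0$. Take $p,q$ in the Hardy space of class $W^{l-1/2,2}$, and take $u|_\Sigma$ of class $W^{l,2}$, with $l\ge3$. The boundary values
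\[
c+p(x)+q(t/x),\qquad c+p(t/y)+q(y)
\]
depend holomorphically on $(t,c,p,q)$. At a marking, omit $q$.

The required map sends these data to the left side of \eqref{thick} on $\Sigma$, together with the jumps across the circles. Its derivative is the Mayer--Vietoris complex which computes $H^*(F_{u_0})$. By elliptic regularity, the topology of the zero set is the $C^0$ topology. Near a regular point, $b$, $e$ and the values of $u$ at finitely many points embed the zero set in a manifold. So the smooth structure does not depend on the cuts.
\end{proof}

\begin{lemma}\label{recog}
Let $s_i\to s$ in a chart of $\mf B_{g,n}$. Let $\mc P_i$ be obtained from $\mc P_{s_i}$ by adding to its $\db$-operator a $\mf g$-valued form $\alpha_i$. Suppose that the $\alpha_i$ vanish on a fixed neighborhood of the nodes, markings and bubble trees, and that $\alpha_i\to0$ smoothly. Then for large $i$ there are $s_i'\to s$ with the same curves, and $\varkappa$-preserving isomorphisms $\mc P_i\cong\mc P_{s_i'}$ which tend uniformly to the identity. They can be chosen to depend continuously on $(s_i,\alpha_i)$. The same holds for the stack of curves with a line bundle.
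\end{lemma}

\begin{proof}
Apply Lemma \ref{sections}, with $e=\alpha$, to the bundle of $\varkappa$-preserving isomorphisms $\mc P_{s'}\to\mc P_{s''}$, where $s'$ and $s''$ have the same curve. At the identity section the cokernel is $H^1(\mc P(\mf g))$. Variations of $s''$ span it, because the chart is smooth over the stack. Now use the implicit function theorem.
\end{proof}

\section{GLSM Spaces and the Gauged Witten Equation}\label{s3}

\subsection{The GLSM space}

\begin{defn}
A {\bf GLSM space} is a connected K\"ahler manifold $(V,\omega_V)$ with a holomorphic $\hat G$-action, a moment map $\hat\mu:V\to\hat{\mf k}$ for $\hat K$, and a holomorphic function $W$ with $W(gx)=\chi(g)W(x)$. We require $0$ to be a regular value of the $\mf k$-component $\mu$ of $\hat\mu$.
\end{defn}

Write $\mc X_\xi$ for the infinitesimal action. Our conventions are $\nabla\langle\hat\mu,\xi\rangle=J\mc X_\xi$ and $d^cf=-df\circ J$. Thus $\langle\mu(e^{it\xi}x),\xi\rangle$ has derivative $|\mc X_\xi|^2$ in $t$ for $\xi\in\mf k$. Let $\hat\omega\in H^2_{\hat G}(V;\mb R)$ be the class of $(\omega_V,\hat\mu)$, and put
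\[
Z=\overline{\Crit W\cap\Vs}.
\]

\begin{hyp}\label{hyp}
(a) There is a smooth $\hat K$-invariant function $f$ on $V$, proper and bounded below on $Z$, with the following property. For each $R>0$ there is $c$ such that
\[
(dd^cf)_x\ge0,\qquad df_x\big(J\mc X_{\mu(x)-\tau}\big)>0
\]
whenever $x\in Z$, $f(x)\ge c$, $\tau\in\mf r$ and $|\tau|\le R$.

(b) Trees of holomorphic spheres of bounded area which meet a given compact subset of $Z$ stay in a compact subset of $V$.
\end{hyp}

By (a), the set $Z\cap\mu^{-1}(0)$ is compact, and so is $X$. Condition (b) holds if $V$ is aspherical or has a plurisubharmonic exhaustion.

\begin{lemma}\label{examples}
Hypothesis \ref{hyp} holds for every linear action on a Hermitian vector space for which $X$ is compact. It also holds under the hypotheses of \cite[Section 3.1]{TX2}.
\end{lemma}

\begin{proof}
Only (a) needs proof. In the linear case take $f=|x|^2/4$, and let $\mu_0$ be the quadratic part of $\mu$. Then $df(J\mc X_{\mu-\tau})=|\mu_0|^2+O(|x|^2)$. So it suffices to show that $|\mu_0(x)|\ge\epsilon|x|^2$ for large $x\in Z$. If this fails, there are $x_i\to\infty$ in $Z$ with $x_i/|x_i|\to y$ and $\mu_0(y)=0$. By the Kempf--Ness theorem, some homogeneous $G$-invariant polynomial of positive degree is nonzero at $y$. It is then unbounded on $Z$, which contradicts the compactness of $X$.

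In \cite{TX2} one has $f=\langle\mu,\xi\rangle$ with $\xi$ central, and the weak inequalities hold for all central $\tau\in\mf k$. On $Z$, the algebra $\mf r$ acts through the center of $\mf k$. Replacing $\tau$ by $\tau+\xi$ gives $df(J\mc X_{\mu-\tau})\ge|\mc X_\xi|^2$.

Suppose that $\mc X_\xi(x)=0$ at some $x\in Z$ with $f(x)>\max(c,0)$. The Hessian of $f$ at $x$ is $J$-invariant, hence nonnegative. So $x$ is a local minimum of the Morse--Bott function $f$. For $y$ near $x$ we get $f(e^{-it\xi}y)>0$ for all $t\ge0$. By the criterion \eqref{HM} below, such $y$ are not in $\Vs$. This contradicts $x\in Z$.
\end{proof}

\subsection{The semistable locus}

We recall the standard consequences of the convexity of the Kempf--Ness function (see \cite{Mun}). The map $(\xi,x)\mapsto e^{i\xi}x$ is a diffeomorphism from $\mf k\times\mu^{-1}(0)$ onto the open set $\Vs$. Hence $G$ acts properly on $\Vs$, and $Y$ is a K\"ahler orbifold. Moreover
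\begin{equation}\label{HM}
x\in\Vs\iff\lim_{t\to+\infty}\langle\mu(e^{it\xi}x),\xi\rangle>0\quad\text{for all }0\ne\xi\in\mf k .
\end{equation}
For $\rho\in\mf r$, the form $\langle\hat\mu(e^{i(t\xi+a\rho)}x),\xi\,dt+\rho\,da\rangle$ is the differential of a convex function on $\mb R^2$. Its asymptotic slope in $t$ does not depend on $a$. Therefore $\Vs$ and $Z$ are $\hat G$-invariant.

When $\mf k\neq0$, put
\[
b(x)=\min_{\xi\in\mf k,\ |\xi|=1}\langle\mu(e^{i\xi}x)-\mu(x),\xi\rangle .
\]
This function is continuous, $\hat K$-invariant, nonnegative, and positive on $\Vs$. When $\mf k=0$ we have $\Vs=V$, and the arguments which use $b$ are not needed.

\begin{lemma}\label{dense}
Let $u$ be a holomorphic map from a disc to $\Crit W$ which meets $\Vs$. Then $u^{-1}(\Vs)$ has full measure. In particular $u$ takes values in $Z$.
\end{lemma}

\begin{proof}
For $x\in\mu^{-1}(0)$ put $\Phi(e^{i\xi}x)=\int_0^1\langle\mu(e^{it\xi}x),\xi\rangle dt$. This is the Kempf--Ness function, so $d\Phi(J\mc X_\xi)=\langle\mu,\xi\rangle$ on $\Vs$. Hence the closed $(1,1)$-form $\omega_V-dd^c\Phi$ is basic for $G$. Since $d\Phi=0$ along $\mu^{-1}(0)$, it is the pullback of $\omega_Y$.

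Let $\psi$ be a potential of $u^*\omega_V$. Then $\psi-\Phi\circ u$ is subharmonic on $U=u^{-1}(\Vs)$. It tends to $-\infty$ at boundary points of $U$ in the disc, because $Z\cap\mu^{-1}(0)$ is compact and $\Phi(e^{i\xi}x)\ge b(x)(|\xi|-1)$. Its extension by $-\infty$ is therefore subharmonic on the disc, and so it is finite almost everywhere.
\end{proof}

\subsection{The equation}

Fix a smooth Hermitian metric on $\omega_{\log}$ over the universal curve of $\M_{g,n}$. It induces a metric with cylindrical ends on each component $\Sigma$ of a core with its ends removed. Components contracted by the stabilization become flat cylinders. We multiply the area forms by a constant $\lambda\ge1$. As in \cite[Lemma 9.2]{TX2}, the area must be large when $n=0$; otherwise $\lambda$ is arbitrary.

A {\it gauged map} on $\Sigma$ consists of a $\hat K$-bundle $P$, a unitary isomorphism $\varkappa:P(\chi)\to\omega_\st$, a connection $A$ inducing the Chern connection of $\omega_\st$, and a section $u$ of $P(V)$. Write
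\[
*F_A=\kappa_A+\tau,\qquad\kappa_A\in P(\mf k),\quad\tau\in\mf r .
\]
The term $\tau$ depends only on the metric. It is bounded in $L^\infty$ and in $L^1$, uniformly in the curve and in $\lambda$, and it vanishes on flat cylinders. Through $\varkappa$, the function $W$ gives a $(1,0)$-form $\mc W(u)$. The {\it gauged Witten equation} is
\begin{equation}\label{GW}
\db_Au+\nabla\mc W(u)=0,\qquad m(A,u):=\kappa_A+\mu(u)=0 .
\end{equation}
A solution is {\it bounded} if it takes values in a compact $\hat K$-invariant set and has finite energy
\[
\mc E=\frac12\int_\Sigma|d_Au|^2+|\kappa_A|^2+|\mu(u)|^2+2|\nabla\mc W(u)|^2 .
\]

\section{Analytical Properties of Solutions}\label{s4}

\subsection{Holomorphicity}

The next lemma is \cite[Theorem 4.1]{TX2}. We give a short proof which works in every phase.

\begin{lemma}\label{hol}
A bounded solution satisfies $\db_Au=0$ and takes values in $\Crit W$.
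\end{lemma}

\begin{proof}
We have $d(\mc W(u))=\db_Au\wedge d\mc W(u)$. By \eqref{GW}, this is a fixed nonzero multiple of $|\nabla\mc W(u)|^2d{\rm vol}$. Differentiating the R-symmetry gives $|W|\le C|\nabla W|$ on compact sets. Since the energy is finite, on each end $\oint\mc W(u)\to0$ along some sequence of circles going to infinity. Stokes' theorem gives $\nabla\mc W(u)=0$.
\end{proof}

From now on, all solutions are understood to have these two properties. The connection makes $\mc P=P\times_{\hat K}\hat G$ holomorphic. So a solution consists of holomorphic data $(\mc P,\varkappa,u)$ and a {\it metric}, by which we mean a reduction of $\mc P$ to $\hat K$ for which $\varkappa$ is unitary.

\begin{lemma}[cf.\ \cite{CGMS,Ott}]\label{local}
Consider a sequence of solutions on a disc, with smoothly convergent area forms, and possibly with trees of spheres attached in the fibres. Suppose that the total energies are bounded and that all images lie in one compact set. Then near each point a subsequence converges, in the sense of Gromov and in suitable holomorphic trivializations, to a solution with bubble trees. Away from the roots, sections and metrics converge smoothly. If the energies tend to zero, then $\mu(u_i)$ and $d_{A_i}u_i$ tend to zero with all derivatives on compact sets.
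\end{lemma}

\begin{proof}
The curvatures are bounded by \eqref{GW}. By Uhlenbeck's theorem, the connections on a small disc are bounded in $W^{1,p}$ for $p>2$ in a suitable gauge. Hence there are holomorphic trivializations in which the metrics are bounded in $W^{2,p}$. In these trivializations the $u_i$ are holomorphic maps of bounded area into a compact subset of $V$, so Gromov's theorem applies. The equation $m=0$ passes to the weak limit. The rest follows by elliptic regularity.
\end{proof}

\subsection{Asymptotic behavior}

Call a cylinder in a core {\it thin} if it lies over a small neighborhood of a node or marking in the universal stable curve. It has a coordinate $z=e^{-s-it}$ for which $\log|dz/z|$ is $C^1$-close to a constant. The frame $dz/z$ reduces $\mc P$ to $G$. So where $u$ lies in $\Vs$, it defines a holomorphic map $\bar u$ to $Y$.

\begin{lemma}\label{neck}
Given a compact set $Q\subset V$, there are $\hbar,\delta,C>0$ with the following property. Suppose that a solution on a sufficiently thin cylinder $[s_0,s_1]\times S^1$, possibly infinite, takes values in $Q$ and has energy less than $\hbar$ on each subcylinder of length one. Then $u\in\Vs$ on $[s_0+1,s_1-1]\times S^1$, and there
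\[
|d\bar u(s,t)|\le Ce^{-\delta\min(s-s_0,\ s_1-s)} .
\]
\end{lemma}

\begin{proof}
Let $\epsilon>0$. By Lemma \ref{local}, if $\hbar$ is small and the cylinder is thin enough, then $|\mu(u)|\le\epsilon$ and $|d\bar u|\le\epsilon$ on the smaller cylinder. In particular $\bar u$ lies in a fixed compact subset of $Y$. Cover this subset by finitely many orbifold charts, and let $k$ be a common multiple of the orders of their groups.

Given $L$, for small $\epsilon$ each piece $[s-L,s+L]\times S^1$ maps into one chart. It lifts to this chart on the $k$-fold cover. The derivative of the lift has no constant Fourier mode. So $\epsilon(s)=\sup_t|d\bar u(s,t)|$ satisfies
\[
\epsilon(s)\le C'e^{-L/k}\sup_{|s'-s|\le L}\epsilon(s'),
\]
with $C'$ independent of $L\ge 1$. Choose $L$ with $C'e^{-L/k}\le1/2$ and iterate.
\end{proof}

\begin{prop}\label{extend}
Consider a bounded solution on $\Sigma$ which meets $\Vs$. The last condition is automatic if $\Sigma$ has an end.
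\begin{enumerate}
\item The data $(\mc P,\varkappa,u)$ extend uniquely to a smooth twisted curve, with faithful local groups and with the ends mapped to $\Vs$.
\item The image of $u$ lies in a compact subset of $Z$ which is independent of the solution, the curve and $\lambda$.
\item If the extension has class $\beta$, then $\mc E=\langle\hat\omega,\beta\rangle+\int_\Sigma\langle\hat\mu(u),\tau\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
On an end, $\mu(u)\to0$ and $d_Au\to0$ by Lemma \ref{local}, and $\bar u$ has a limit by Lemma \ref{neck}. Let $k$ be the order of its monodromy in an orbifold chart. By Riemann's theorem, $\bar u$ extends to a disc modulo $\mb Z_k$. Pulling back $\Vs\to Y$ gives (1).

By Lemma \ref{dense}, the section $u$ lies in $Z$. For holomorphic $u$ and a unit tangent vector $v$ one has
\[
\Delta f(u)=dd^cf\big(d_Au(v),Jd_Au(v)\big)-df(J\mc X_{*F_A}),
\]
as in \cite{CGMS}. Here $-{*F_A}=\mu(u)-\tau$, so the right side is positive where $f(u)\ge c$. Since $f(u)<c$ far out on the ends, the maximum principle gives (2).

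For a solution, the energy density is the Chern--Weil form $u^*\omega_V-d\langle\hat\mu(u),A\rangle$ plus $\langle\hat\mu(u),\tau\rangle\,d{\rm vol}$. Near an end there is a unique metric for which $\mu(u)=0$, and it is smooth on the twisted curve. The metric of the solution approaches it with all derivatives. Interpolating between the two far out on the ends gives (3).
\end{proof}

\subsection{The Hitchin--Kobayashi correspondence}

\begin{thm}\label{HK}
Let $(\mc P,\varkappa,u)$ be holomorphic data on the twisted compactification of $\Sigma$. Suppose that $u$ lies in $\Crit W$, meets $\Vs$, and maps the ends to $\Vs$. Then at most one metric gives a bounded solution. Such a metric exists if $\Sigma$ has an end. For closed $\Sigma$ it exists if some metric satisfies
\begin{equation}\label{crit}
\int_\Sigma\big(b(u)-2|m(A,u)|\big)>0 .
\end{equation}
\end{thm}

\begin{proof}
Changing the metric amounts to applying $e^{i\xi}$, with $\xi$ a section of $P(\mf k)$. The derivative of $m$ in the direction $i\xi$ is the operator $\mc L$ defined by
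\[
\langle\mc L\xi,\xi'\rangle=\langle d_A^*d_A\xi,\xi'\rangle+\langle\mc X_\xi(u),\mc X_{\xi'}(u)\rangle .
\]
Pair this with $\xi$, integrate along $e^{it\xi}$ for $0\le t\le1$, and use Kato's inequality. Where $\xi\ne0$ this gives
\begin{equation}\label{kato}
\Delta|\xi|\ \ge\ \Big\langle\mu(e^{i\xi}u)-\mu(u),\frac{\xi}{|\xi|}\Big\rangle-|m(A,u)|-|m(e^{i\xi}(A,u))| .
\end{equation}

Suppose that both metrics give bounded solutions. Then $|\xi|$ is subharmonic, and it tends to zero on the ends. So it is constant. The first term on the right of \eqref{kato} is positive where $u\in\Vs$, so the constant is zero. This proves uniqueness.

For existence, start with a metric which is smooth on the twisted curve and has $\mu(u)=0$ near the ends. Then $m_0=m(A,u)$ decays exponentially, while $b(u)$ is bounded below by a positive constant on the ends. So \eqref{crit} holds if there is an end. Thus in either case we can choose a smooth compactly supported function $q<b(u)-2|m_0|$ with $\int q=0$. By conformal invariance, $\Delta\phi=q$ has a solution $\phi$ which is smooth on the compactified curve.

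On the group of complex gauge transformations of class $W^{2,2}$, consider the ordinary differential equation
\[
\dot gg^{-1}=i\vartheta,\qquad\mc L_{g(A,u)}\vartheta=-m_0,\qquad g(0)=1 .
\]
The operator $\mc L:W^{2,2}\to L^2$ is invertible. Indeed, $|\mc X_\vartheta(gu)|\ge\epsilon|\vartheta|$ on the ends and on a fixed disc, so $\mc L$ is coercive by the Kato and Poincar\'e inequalities. Along the solution $(A_t,u_t)=g(t)(A,u)$ we have $m(A_t,u_t)=(1-t)m_0$. It remains to show that the solution exists up to $t=1$.

Write $g(t)=ke^{i\xi}$ with $k$ unitary. By \eqref{kato}, the function $|\xi|-\phi$ is strictly subharmonic on the relatively compact set $\{|\xi|>1\}$. Hence
\[
|\xi|\le1+\max\phi-\min\phi .
\]
It follows that $\mc L$ is uniformly coercive and that $F_{A_t}$ is uniformly bounded. By the Weitzenb\"ock formula, $\vartheta$ is bounded in the $W^{2,2}$ norm defined by $A_t$. Then $\dot A_t=\pm*d_{A_t}\vartheta$ is bounded in $L^2\cap L^4$, by the Kato and Sobolev inequalities. So $A_t-A$ is bounded in $L^2\cap L^4$. This bounds $\dot A_t$, and hence $A_t-A$, in the $W^{1,2}$ norm defined by $A$. Therefore $\vartheta$ is bounded in the $W^{2,2}$ norm defined by $A$, and the solution continues to $t=1$. The resulting metric is smooth by elliptic regularity, and it gives a bounded solution.
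\end{proof}

\section{Moduli Space of Stable Solutions}\label{s5}

\subsection{Stable solutions}

The inertia orbifold is $IY=[\{(v,\gamma)\in\Vs\times G:\gamma v=v\}/G]$. A {\it sector} is a component of $IY$ which meets $IX$. It has an order and an age. The value and the monodromy of $\bar u$ at an end give a point of $IY$. Since $dx/x=-dy/y$ at a node, the values on the two branches are related by
\[
{\rm inv}(v,\gamma)=(\zeta v,\gamma^{-1}).
\]
We have $W\circ{\rm inv}=-W$. The map $\Delta=({\rm id},{\rm inv}):IY\to IY^2$ is a proper immersion.

\begin{defn}
A {\it stable solution} over a marked nodal curve consists of
\begin{itemize}
\item a bounded solution meeting $\Vs$ on each component of the core;
\item at each node of the core, an isomorphism in $IY$ between the value on one branch and inv of the value on the other;
\item a holomorphic map from each bubble tree to the fibre of $P(V)$ over its root, which agrees with $u$ there.
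\end{itemize}
Every rational component with fewer than three special points must have positive energy.

A {\it stable quasimap} is a point of $\mf B_{g,n}$ with a holomorphic section $u$ of $\mc P(V)$. We require that $u$ maps the core to $\Crit W$, that it maps the ends and some point of the core to $\Vs$, and that $\hat\omega$ has positive degree on every rational component with fewer than three special points.
\end{defn}

For aspherical $V$ there are no bubble trees, and in the geometric phase these are the stable solutions of \cite{TX2}. For linear $V$, quasimaps of this kind were introduced in \cite{FJR2}.

By Theorem \ref{HK} and Proposition \ref{extend}, the degree of $\hat\omega$ on a flat cylinder of the core is nonnegative. It vanishes exactly when $u$ is {\it constant} there, which means that $u\in\Vs$ and $\bar u$ is constant. The degree is also nonnegative on each component of a bubble tree. Hence stability is an open condition among holomorphic sections which map the core to $\Crit W$.

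Fix a class $\beta\in H_2^{\hat G}(V;\mb Q)$ and sectors at the markings. Over a chart of $\mf B_{g,n}$, the holomorphic sections form a complex space \cite{Dou}. So stable quasimaps of this type form a complex analytic stack $\M$. A sequence converges in $\M$ if the curves and bundles converge in a chart and the sections converge uniformly.

By Proposition \ref{extend}, the energy of stable solutions of this type is bounded independently of $\lambda$. By Hypothesis \ref{hyp}(b), their images lie in one compact set. Since $\int|\mu(u)|^2\le2\mc E$, there is $\lambda_0$ such that for $\lambda\ge\lambda_0$ every such solution on a closed core meets a fixed compact subset of $\Vs$. When $n=0$ we assume $\lambda\ge\lambda_0$.

\begin{thm}\label{moduli}
Stable solutions modulo gauge correspond bijectively to stable quasimaps modulo isomorphism. The stack $\M$ is compact and separated, and has finite stabilizers.
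\end{thm}

\subsection{Proof of Theorem \ref{moduli}}

\begin{lemma}\label{compact}
Every sequence of stable solutions of the given type, with convergent scales $\lambda_i$, has a subsequence whose quasimaps converge to the quasimap of a stable solution.
\end{lemma}

\begin{proof}
Count the area of a bubble tree as energy located at its root. Take $\hbar$ smaller than the area of any nonconstant sphere in the compact set containing the images. By Lemma \ref{neck} and stability, each flat cylinder of a core contains a unit cylinder of energy at least $\hbar$.

Pass to a subsequence whose stabilizations converge. The cores then consist of a convergent thick part and finitely many thin chains of cylinders. In the chains, choose sequences of unit cylinders of energy at least $\hbar$, whose distances from each other and from the thick part tend to infinity. Here different components are at infinite distance. By the energy bound, after passing to a subsequence, no further sequence can be added along any subsequence.

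By Lemma \ref{local}, the solutions subconverge at bounded distance from the thick part and from each chosen cylinder. In the second case the limit lives on $\mb R\times S^1$ and has positive energy, bubbles included. These limits give the components of the limit core, together with their bubble trees.

What remains is a finite number of necks. Each may be broken by one node or end at a marking. By maximality, Lemma \ref{neck} applies to a neck after collars of bounded length are removed. So after removing collars of length $R$, its image under $\bar u_i$ has diameter at most $Ce^{-\delta R}$. For large $R$ the image lies in one orbifold chart, given by a holomorphic slice $O\subset\Vs$. We may assume that the monodromy is constant, of order $k$.

Write the neck as $\{xy=t_i\}/\mb Z_k$ with $t_i\to0$, and lift $\bar u_i$ to $O$. By the diameter estimate, the lifts subconverge uniformly to a continuous map on $\{xy=0\}$. This gives the matching at the limit node. The lifts also trivialize $\mc P_i$ on the neck. Markings are treated in the same way.

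We now have convergent holomorphic trivializations near all nodes, markings and bubble trees, and smooth convergence elsewhere. Patch these identifications with cut-off functions. Lemma \ref{recog} then gives convergence in $\M$.
\end{proof}

\begin{lemma}\label{sep}
Let $x_i\to x$ and $x_i'\to x'$ be convergent sequences of stable quasimaps over charts of $\mf B_{g,n}$. Then any isomorphisms $\phi_i:x_i\to x_i'$ subconverge to an isomorphism $x\to x'$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $\Sigma_0$ be a compact connected surface with nonempty boundary. Suppose that two sequences of bundles converge on $\Sigma_0$, and that their sections converge near $\partial\Sigma_0$ to sections with values in $\Vs$. Then isomorphisms $\phi_i$ which preserve $\varkappa$ and the sections subconverge on the interior. Indeed, they are bounded on $\partial\Sigma_0$, because $G$ acts properly on $\Vs$. In a faithful representation we have $\Delta\log|\phi_i^{\pm1}|\ge-C$. So $\phi_i^{\pm1}$ are bounded on $\Sigma_0$.

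The $\phi_i$ induce isometries of the punctured cores. Let $\Sigma$ be a component of the punctured core of $x$. After passing to a subsequence, either the $\phi_i$ converge on $\Sigma$ to an isometry onto a component for $x'$, or they push compact subsets of $\Sigma$ into an end of $x'$.

In the second case $\Sigma$ is a flat cylinder, because $\M_{g,n}$ is separated. Choose a closed annulus $\Sigma_0\subset\Sigma$ whose interior contains all roots and all points not mapped to $\Vs$. On $\phi_i(\Sigma_0)$, the quasimaps $x_i'$ have no bubble trees and converge to a constant one. By the observation, $x$ has no bubble tree on $\Sigma$ and is constant there. This contradicts stability.

By symmetry, the components of the two cores correspond bijectively. Apply the observation to each component with small discs around its ends removed. If the core is smooth and closed, remove instead a disc on which both limits lie in $\Vs$ and have no roots; it exists by Lemma \ref{dense}. Thus the $\phi_i$ subconverge on the punctured cores, together with their bundles. The maximum principle in local coordinates extends the convergence of $\phi_i^{\pm1}$ uniformly across the ends.

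Finally, near a root we have one sequence of holomorphic curves in the product of a disc with $V$, with two stable limits. The uniqueness of stable limits \cite[Section 5.4]{MS} gives convergence on the bubble trees.
\end{proof}

Proposition \ref{extend} assigns a stable quasimap to each stable solution. By Theorem \ref{HK}, this assignment is injective, and its image contains all quasimaps whose core has an end.

Now consider a smooth closed core. We may discard the bubble trees, since this does not increase the energy bound. Let $\Lambda$ be the set of $\lambda\ge\lambda_0$ for which a solution metric exists. It is open because $\mc L$ is invertible. It is closed by Lemmas \ref{compact} and \ref{sep}.

To see that $\Lambda$ is nonempty, change any metric by the pointwise negative gradient flow of the Kempf--Ness function. Along this flow $|\mu(u)|$ does not increase. By Lemma \ref{dense}, the section tends to the compact set $Z\cap\mu^{-1}(0)$ almost everywhere. So after some time $\int(b(u)-2|\mu(u)|)>0$. Rescaling multiplies this integral by $\lambda$ and leaves $\int|\kappa_A|$ unchanged. Hence \eqref{crit} holds for large $\lambda$. Thus $\Lambda=[\lambda_0,\infty)$, and the assignment is bijective.

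The two lemmas now show that $\M$ is compact and separated. A stabilizer is a compact complex subgroup of an affine group, so it is finite. This proves Theorem \ref{moduli}. \qed

\subsection{Decorated graphs}

A {\it decorated graph} $\sG$ is a stable graph $\Gamma$, possibly disconnected, with a class $\beta_v$ at each vertex and a sector at each half-edge. Tails count as half-edges. The two sectors of an edge must be exchanged by inv. Let $k_\sG$ be the product of the orders of all these sectors.

We define $\M_\sG$ as the product of the moduli spaces of the vertices, pulled back along $\Delta$ at each edge. It is again compact and separated, with finite stabilizers. It is a stack of sections over the stack $\mf B_\sG$ obtained by gluing the curves and bundles of the vertices along the edges. The map
\begin{equation}\label{unglue}
\mf B_\sG\to\prod_v\mf B_{g_v,n_v}
\end{equation}
is a separated representable submersion. Its fibres are the choices of gluing of the bundles. Formula \eqref{dimB} holds for $\mf B_\sG$ with $\dim_{\mb C}\M_\Gamma$ in place of $3g-3+n$.

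\section{Witten Charts and Virtual Cycles}\label{s6}

\subsection{Witten charts}

Put $W_n(y_1,\dots,y_n)=\sum_aW(y_a)$ on $IY^n$. Let $\mc D$ be a compact complex orbifold. Orbifolds need not be effective.

\begin{defn}\label{chart}
A {\it Witten chart} of dimension $d$ over $(n,\mc D)$ is a tuple $\mc K=(T,O,\mf s,\ev,\st)$, where
\begin{enumerate}
\item $T$ is a smooth orbifold and $O$ is a real vector bundle on $T$;
\item $TT-O$ has rank $d$ and is equipped with a stable complex structure;
\item $\ev:T\to IY^n$ is a submersion, and $\st:T\to\mc D$ is a smooth map;
\item $\mf s$ is a continuous section of $O$, and $\re W_n\circ\ev\ge0$ on $\mf s^{-1}(0)$;
\item the {\it support} $\mf s^{-1}(0)\cap\{\re W_n\circ\ev=0\}$ is compact and is mapped to $IX^n$.
\end{enumerate}
\end{defn}

Let $\Omega_d(n,\mc D)$ be the abelian group generated by Witten charts under disjoint union, with the following relations.
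\begin{itemize}
\item {\it Restriction} to a neighborhood of the support.
\item {\it Cobordism} through Witten charts with boundary. This includes homotopies of $\mf s$ which satisfy (4) and (5) on $T\times[0,1]$.
\item {\it Reduction.} Suppose that $O=O'\oplus O''$, that the component $\mf s''$ is smooth, and that $\mf s''$ is transverse to zero on each fibre of $\ev$. Then $\mc K$ is identified with $(\{\mf s''=0\},O',\mf s')$.
\end{itemize}
Let $U$ be a neighborhood of $IX$. Cutting $T$ down to a small compact neighborhood of the support gives a stably complex derived orbifold with boundary. So $\Omega_d(n,\mc D)$ maps to the complex derived orbifold bordism \cite{Par} of the pair $(U^n\times\mc D,\{\re W_n>0\})$.

By (4), the product of two Witten charts is a Witten chart. If $\mc K$ is a chart over $(n+2,\mc D)$, its fibre product with $\Delta$ in the last two factors is a chart $\Delta^!\mc K$ over $(n,\mc D)$. This holds because $\Delta$ is proper and $W_2\circ\Delta=0$. Both operations respect the relations.

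\subsection{The virtual fundamental class}

Restrict $\mc K$ to $\ev^{-1}(U^n)$. The complement of the support is the union of the open sets $T_1=\{\mf s\ne0\}$ and $T_2=\{\re W_n\circ\ev>0\}$. So $T$ has a fundamental class in $H_*(T,T_1\cup T_2)$, and the Thom class of $O$ pulls back to $H^*(T,T_1)$. We use rational coefficients, twisted by the orientation sheaf for these two classes. Their cap product lies in $H_d(T,T_2;\mb Q)$. Pushing forward gives classes
\begin{equation}\label{class}
[\mc K]\in H_d\big(U^n\times\mc D,\{\re W_n>0\};\mb Q\big).
\end{equation}
They are compatible as $U$ shrinks. They respect the three relations, by excision, homotopy invariance and the multiplicativity of Thom classes.

We use the Thom--Sebastiani theorem in the following form \cite{Mas1}. Let $f_1,f_2$ be holomorphic functions on two complex manifolds. Then enlarging the supports gives an isomorphism
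\[
R\Gamma_{\{\re f_1\le0\}}\mb Q\boxtimes R\Gamma_{\{\re f_2\le0\}}\mb Q\ \longrightarrow\ R\Gamma_{\{\re(f_1+f_2)\le0\}}\mb Q
\]
along $f_1^{-1}(0)\times f_2^{-1}(0)$. The statement is local, so it also holds on orbifolds. The sheaves are constructible and $IX$ is compact, so $\mc H$ is finite-dimensional. Hence the inverse limit over $U$ of the groups in \eqref{class} is the degree $d$ part of $\mc H_*^{\otimes n}\otimes H_*(\mc D)$. Under this identification, products of charts give tensor products.

Since $W_2\circ\Delta=0$, intersection with $\Delta$ defines a linear form $\eta$ on $\mc H_*^{\otimes2}$. This is the intersection form of vanishing cycles. It is nondegenerate by their self-duality \cite{Mas2}, but our proofs do not use this. We have
\begin{equation}\label{contract}
[\Delta^!\mc K]=({\rm id}\otimes\eta)[\mc K].
\end{equation}
Indeed, $\ev$ is a submersion, so the fibre product computes the intersection with $\Delta$. This intersection factors through homology relative to $\{\re W_n>0\}\cup\{\re W_2>0\}$, which contains $\{\re W_{n+2}>0\}$. There it equals ${\rm id}\otimes\eta$ by the K\"unneth formula.

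\section{The Main Theorem on the Virtual Cycle}\label{s7}

\begin{thm}\label{main2}
Assume Hypothesis \ref{hyp}. For each decorated graph $\sG$ with $n$ tails there is a Witten chart $\mc K_\sG$ over $(n,\M_\Gamma)$ with support $\M_\sG$, whose maps extend evaluation and stabilization. Its class in $\Omega_*(n,\M_\Gamma)$ is independent of the choices in the construction. Its dimension is given by Theorem \ref{main}(1), and in $\Omega_*$ one has
\[
\mc K_{\sG_1\sqcup\sG_2}=\mc K_{\sG_1}\times\mc K_{\sG_2},\qquad\mc K_\sP=\Delta^!\mc K_{\tilde\sP}.
\]
The classes $[\M_\sG]^\vir:=k_\sG[\mc K_\sG]$ have all the properties in Theorem \ref{main}.
\end{thm}

\section{Constructing the Virtual Cycle. I. The Base}\label{s8}

The stabilizers of $\mf B_\sG$ are not compact. We first replace this stack by a quotient by a compact group.

\begin{defn}
A {\it base} for $\sG$ consists of a quotient stack $B=[S/\mathbf K]$ of a smooth manifold by a compact Lie group, a representable submersion $B\to\mf B_\sG$, and a continuous lift $j:\M_\sG\to B$ of the forgetful map.
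\end{defn}

The fibre product of two bases over $\mf B_\sG$ is a base. Bases pull back along separated representable maps such as \eqref{unglue}. They also pull back along the gerbe of a marking or a node. Indeed, such a gerbe is the quotient by $U(1)$ of the unit circle bundle of the tangent line to a branch.

\begin{prop}\label{base}
Every decorated graph has a base.
\end{prop}

\begin{proof}
By these remarks we may assume that $\Gamma$ has one vertex and no edges, and we may ignore the gerbe sections.

{\it Step 1: a polarization.} Let $C\to\M$ be the family of coarse curves. Consider the real class
\[
u^*\hat\omega+a\,c_1(\omega_\st)+\epsilon\,c_1(\omega_{\log})
\]
on the compact space underlying $C$. Near a given curve, the degrees of a class on components are sums of its degrees on the components of that curve. By compactness, each class therefore has only finitely many such degrees. So by stability, our class is positive on every component if $\epsilon>0$ is small and $a$ is large. Write it as a real combination of finitely many integral \v Cech classes, and approximate the coefficients by rational numbers. We obtain a topological line bundle $L$ on $C$ of positive degree on all components.

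Call a function on $C$ relatively smooth if, locally, it is a continuous family, parametrized by $\M$, of smooth functions on the total space of a versal family of curves. Such functions admit partitions of unity. So $L$ has a relatively smooth structure and a fibrewise connection, which make it holomorphic on each curve.

On a neck $\{xy=t\}$, the $(0,1)$-part of the connection is $\alpha_1d\bar x+\alpha_2d\bar y$ with $\alpha_1,\alpha_2$ continuous. Take the Cauchy transform of $\alpha_1$ in $x$ and that of $\alpha_2$ in $y$, after extending both by zero. Their sum is a $\db$-primitive which is continuous in all variables, also at $t=0$. So $L$ has continuously varying holomorphic frames on the necks, and likewise on discs. By Lemma \ref{recog}, it defines a continuous map from $\M$ to the relative Picard space $\mf{Pic}\to\mf B_{g,n}$.

{\it Step 2: framings.} After replacing $L$ by a power, the image of $\M$ lies in a finite type open substack $\mf U\subset\mf{Pic}$ on which $L$ is very ample and $H^1(L)=0$. The total space of $\mc P$ is a scheme, affine and of finite type over the coarse curve. Its sheaf of algebras is generated by a coherent equivariant subsheaf. Since $\mf U$ is of finite type, there are a representation $R$ of $\hat G$ and an integer $l$ with the following two properties at every point of $\mf U$. First, $H^1(\mc P(R)\otimes L^l)=0$. Second, bases of $H^0(L)$ and of $H^0(\mc P(R)\otimes L^l)$ define an equivariant closed embedding
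\[
\mc P\hookrightarrow\mb V:={\rm Tot}\big(R^{\oplus N_1}\otimes\mc O(l)\to\mb P^{N_0-1}\big).
\]
Here $N_0,N_1$ are the dimensions of the two spaces. We treat separately the open and closed parts on which they are constant.

The orbits in $\mc P$ are closed and have finite stabilizers. So $\mc C$ embeds in the separated Deligne--Mumford stack $[\mb V^{\rm s}/\hat G]$, where $\mb V^{\rm s}$ is the locus of such orbits.

Let $S$ be the stack of curves with $\mc P,\varkappa,L$ and the two bases. The embedded curve and its markings determine all these data except $\varkappa$. Proper substacks of a separated Deligne--Mumford stack form a separated algebraic space \cite[Theorem 1.1]{OS}. The choice of $\varkappa$ is separated and representable. Thus $S$ is a separated algebraic space. It is smooth over $\mf B_{g,n}$, so it is a complex manifold. We have
\[
\mf U=[S/\mathbf G],\qquad\mathbf G=(GL_{N_0}\times GL_{N_1})/\{(t,t^l):t\in\mb C^*\}.
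\]

{\it Step 3: reduction.} The map $\M\to[S/\mathbf G]$ gives a principal $\mathbf G$-bundle on the compact orbispace $\M$. Reduce it to a maximal compact subgroup $\mathbf K$, using a partition of unity and centers of mass in $\mathbf G/\mathbf K$. This gives the lift $j:\M\to[S/\mathbf K]$. The maps $[S/\mathbf K]\to\mf U\to\mf B_{g,n}$ are representable submersions.
\end{proof}

\section{Constructing the Virtual Cycle. II. The Chart}\label{s9}

Fix a base $(B,j)$ for $\sG$. Let $N$ be the vertical tangent bundle of $B\to\mf B_\sG$. The space
\[
M_B=B\times_{\mf B_\sG}\M_\sG\ \longrightarrow\ \M_\sG
\]
is a family of manifolds with vertical tangent bundle $N$, and $j$ is a section of it. Let $\mathbf z$ be the reduced divisor of the markings which correspond to tails.

\subsection{The thickened moduli space}

\begin{defn}
An {\it obstruction datum} is a Hermitian vector bundle $E$ on $B$ with a smooth complex linear family $e\mapsto\nu_e$ of forms on $\mc P(V)$ as in \eqref{thick}. We require that
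\begin{equation}\label{onto}
E\to H^1(\mc C,F_u(-\mathbf z)),\qquad e\mapsto[\nu_e(u)],
\end{equation}
is onto at every point of $j(\M_\sG)$.
\end{defn}

Such data exist. At one point, Serre duality and unique continuation show that $H^1$ is spanned by forms supported away from the nodes and markings. Extend these to compactly supported forms on the family over $S$. By the Peter--Weyl theorem, we can approximate them by forms which lie in a finite-dimensional $\mathbf K$-representation and are supported in a fixed invariant compact set. Surjectivity is an open condition by Lemma \ref{sections}. So by compactness a finite sum of such representations suffices.

Let $T$ be the space of triples $(b,e,u)$ with $b\in B$, $e\in E_b$, and $u$ a solution of \eqref{thick}. Condition \eqref{onto} says that the linearized equation in $(e,u)$ is onto jointly with evaluation at $\mathbf z$. By Lemma \ref{sections}, we may shrink $T$ to a neighborhood of $j(\M_\sG)$ on which the following hold.
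\begin{itemize}
\item $T$ is a smooth orbifold.
\item $T\to B$ is a submersion, and $\ev:T\to IY^n$ is a submersion on its fibres.
\item At each point with $e=0$, the map \eqref{onto} is onto. Such a point lies in $M_B$ exactly when $u$ maps the core to $\Crit W$.
\end{itemize}

\subsection{The section}

Use the map $\omega_\st\to\omega_{\log}$ to regard $d\mc W(u)$ as a section of $\omega_{\log}\otimes F_u^*$. Define a section $\sigma$ of $E^*$ over $T$ by
\[
\sigma(e')=\frac1{2\pi i}\int_{\mc C}\nu_{e'}(u)\wedge d\mc W(u).
\]
Let $\sigma^*$ be the dual section of $E$, so that $\sigma(\sigma^*)=|\sigma|^2$.

\begin{lemma}\label{residue}
At every point $(b,e,u)$ of $T$ one has $\sigma(e)=W_n(\ev(u))$. Moreover $M_B\cap T=\{e=0,\ \sigma=0\}$.
\end{lemma}

\begin{proof}
The form $\mc W(u)$ is holomorphic near the nodes and markings, with at most simple poles. Its residue at the $a$-th tail is $W(\ev_a(u))$, and its two residues at a node cancel. By Stokes' theorem and \eqref{thick},
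\[
2\pi i\,W_n(\ev(u))=-\int_{\mc C}\db u\wedge d\mc W(u)=\int_{\mc C}\nu_e(u)\wedge d\mc W(u).
\]

If $e=0$, then $d\mc W(u)$ lies in $H^0(\omega_{\log}\otimes F_u^*)=H^1(F_u(-\mathbf z))^*$. Up to a constant, $\sigma$ is its composition with the surjection \eqref{onto}. So $\sigma=0$ if and only if $d\mc W(u)=0$. This means that $u$ maps the core to $\Crit W$.
\end{proof}

Choose a metric on $N$. For $y\in M_B$ near $j(\M_\sG)$, lying over $x\in\M_\sG$, put
\[
h(y)=-\exp_y^{-1}(j(x))\in N_y ,
\]
using the fibrewise exponential map. This vanishes exactly on $j(\M_\sG)$. After shrinking $T$, extend $h$ from the closed subset $M_B\cap T$ to a continuous section of $N$ over $T$. Define
\begin{equation}\label{K}
\mc K_\sG=\big(T,\ E\oplus N,\ \mf s=(e-\sigma^*,\,h),\ \ev,\ \st\big).
\end{equation}

\begin{prop}
The tuple $\mc K_\sG$ is a Witten chart with support $j(\M_\sG)\cong\M_\sG$.
\end{prop}

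\begin{proof}
On $\mf s^{-1}(0)$, Lemma \ref{residue} gives $W_n\circ\ev=\sigma(\sigma^*)=|\sigma|^2\ge0$. Equality holds exactly when $\sigma=0$ and $e=0$, that is, on $M_B$. There the equation $h=0$ cuts out $j(\M_\sG)$, which is compact and is mapped to $IX^n$.

It remains to give the stable complex structure. We have
\[
TT-E-N\cong(T_{T/B}-E)+(TB-N).
\]
Along $e=0$, the bundle $T_{T/B}$ is the kernel of the complex linear operator $\db+\nu$. So the first term is complex near the support. The complex $N\to TB$ represents the pullback of the tangent complex of $\mf B_\sG$, which is a complex stack. The orbifold $T$ is a quotient by a compact group, so it has enough vector bundles and partitions of unity. Near the compact support, this pullback is therefore represented by two complex vector bundles, uniquely up to stabilization and homotopy. For the base in Proposition \ref{base}, these are $T_{S/\mf B}$ and $TS$.
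\end{proof}

\subsection{Independence of choices}

\begin{prop}\label{indep}
The class of $\mc K_\sG$ in $\Omega_*(n,\M_\Gamma)$ is independent of all choices.
\end{prop}

\begin{proof}
Two choices of the metric on $N$ and of the extension of $h$ are joined by a homotopy with constant support.

Next, it suffices to compare an obstruction datum $E$ with a sum $E\oplus E'$. On the larger thickening, consider the sections
\[
(e-\sigma^*,\ e'-t\sigma'^*,\ h),\qquad0\le t\le1 .
\]
On their zero sets $W_n\circ\ev=|\sigma|^2+t|\sigma'|^2$. If this vanishes, then $e=0$, $e'=0$ and $\sigma=0$. Since $E$ alone satisfies \eqref{onto}, the point lies in $M_B$. So the support is constant. At $t=0$, reduction by $e'$ gives the chart for $E$.

Finally, it suffices to compare a base $B$ with a fibre product $B''=B\times_{\mf B_\sG}B'$. Pull back $E$ from $B$, and use the product metric on $N\oplus N'$. The thickening $T''$ comes with a representable submersion $q:T''\to T$, whose vertical tangent bundle is $N'$. For a continuous section $\jmath$ of $q$, put
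\[
h_\jmath(y)=-\exp_y^{-1}\big(\jmath(q(y))\big)\in N'_y
\]
near the image of $\jmath$. The lift $j'$ gives a section of $q$ over $M_B$. Extend it to a continuous section $\jmath_0$ over a neighborhood of the support. Then $(q^*\mf s,h_{\jmath_0})$ is a section of the form \eqref{K} for $B''$.

Deform $\jmath_0$ through nearby continuous sections $\jmath_t$ to a smooth section $\jmath_1$. The sections $(q^*\mf s,h_{\jmath_t})$ give a homotopy of Witten charts, with supports $\jmath_t(j(\M_\sG))$. At $t=1$, reduction by $h_{\jmath_1}$ gives the chart for $B$.

In both reductions, the summand removed from the tangent bundle is identified with the summand removed from the obstruction bundle by the identity map. So the stable complex structures agree.
\end{proof}

\section{Properties of the Virtual Cycles}\label{s10}

We finish the proof of Theorem \ref{main2}. By Proposition \ref{indep}, we are free to choose the data in each case.

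\subsection{The dimension property}

The dimension of \eqref{K} is $2(\dim_{\mb C}\mf B_\sG+{\rm ind}\,F_u)$. By \eqref{dimB}, it equals
\[
\dim_{\mb R}\M_\Gamma+2\big({\rm ind}\,F_u-{\rm ind}\,\mc P(\mf g)\big).
\]
The Riemann--Roch formula for twisted curves \cite[Theorem 7.2.1]{AGV} reads
\[
{\rm ind}\,F=(1-g)\,{\rm rank}\,F+\deg F-\sum_a{\rm age}_aF .
\]
Since $\deg\mc P(\mf g)=0$ and $TY=TV/\mf g$, we obtain (1).

\subsection{Disconnected graphs}

Take the product of the bases and the direct sum of the obstruction data. Then the chart \eqref{K} is the product chart.

\subsection{Composition}

Pull back $B$, $E$ and the metric on $N$ from $\tilde\sP$ along $\mf B_\sP\to\mf B_{\tilde\sP}$. Condition \eqref{onto} persists, since the group $H^1$ for $\sP$ is a quotient of the one for $\tilde\sP$.

A point of the thickening for $\sP$ is a point of the thickening for $\tilde\sP$, together with a gluing of the bundles which matches the two values of $u$. Such a gluing is an isomorphism in $IY$ between one evaluation and inv of the other. Hence
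\[
T_\sP=T_{\tilde\sP}\times_{IY^2,\Delta}IY .
\]
The sections $e$, $\sigma$ and $h$ pull back. The stable complex structures agree, because the linearized matching condition is complex linear. Thus $\mc K_\sP=\Delta^!\mc K_{\tilde\sP}$. Since $k_\sP=k_{\tilde\sP}$, formula \eqref{contract} gives (4).

\subsection{Cutting edge}

A point of $T\times_{\M_\Gamma}\M_\Pi$ is a point of $T$ together with a node of type $\Pi$ of the stabilized curve, with ordered branches. Over this node the core has a chain of nodes. Let their orders be $k_0,\dots,k_l$ and their gluing parameters be $t_0,\dots,t_l$. Since $T\to\mf B_\sG$ is a submersion, the $t_i$ are part of a coordinate system on $T$.

The local equation of the immersed divisor $\iota$ pulls back to $\prod_it_i^{k_i}$ times a nonvanishing function. Therefore
\[
\iota^![T]=\sum_\sP k(\sP)\,[T'_\sP].
\]
Here $T'_\sP$ parametrizes points of $T$ with a node of type $\sP$ with ordered branches, and $k(\sP)$ is the order of that node. Near the compact support the sum is finite.

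Pull back $B$, $E$ and the metric on $N$ along $\mf B_\sP\to\mf B_\sG$. The resulting thickening $T_\sP$ is the gerbe of the chosen node over $T_\sP'$, so it has degree $1/k(\sP)$. Its section is the pullback of $\mf s$. Capping with the Thom class gives
\[
\iota^![\mc K_\sG]=\sum_\sP k(\sP)^2[\mc K_\sP].
\]
Since $k_\sP=k(\sP)^2k_\sG$, this is (3).

\subsection{Concavity}

Consider the homotopy
\begin{equation}\label{off}
(e-t\sigma^*,\ h),\qquad0\le t\le1 .
\end{equation}
On its zero set $W_n\circ\ev=t|\sigma|^2$, and the vanishing of this number forces $e=0$. Under the assumption of (5), we have $\{e=0\}=M_B$ near the support. So the support is constant, and $\mc K_\sG$ equals the chart with section $(e,h)$.

The section $e$ cuts out $M_B$ cleanly, with cokernel ${\rm Ob}$. We may take $j$ and $h$ to be smooth. Then $h$ cuts out $\M_\sG$ transversely in $M_B$, and the excess intersection formula gives (5). This completes the proof of Theorems \ref{main2} and \ref{main}. \qed

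\begin{example}
The same homotopy computes broad invariants of degenerate superpotentials. Let $V=\mb C^N$, let $\hat G$ be a diagonal group with $G$ finite, and let $W$ have an isolated singularity and weights $q_i\in(0,1)$. Take $g=0$ and the sectors $(\gamma,\gamma^{-1},\gamma_0)$, where $\gamma_0={\rm diag}(e^{2\pi iq_i})$. On the coarse curve, the summands of $\mc P(V)$ have degree $0$ in the directions fixed by $\gamma$, and degree $-1$ otherwise. So the holomorphic sections are unobstructed and are parametrized by $V^\gamma$. Evaluation maps them onto $\Delta$.

Let $\rho$ be a $G$-invariant function, positive away from $0$, with the same homogeneity as $|W|$. For small $\epsilon$, classes $\alpha,\alpha'\in\mc H$ in the first two sectors are supported on $\{\re W\le-\epsilon\rho\}$. Over the product of these two sets, \eqref{off} vanishes only at $u=0$. Hence $\langle\alpha,\alpha',1\rangle$ is a positive multiple of $\int_{V^\gamma}\alpha\cup\zeta^*\alpha'$, the classical pairing of the singularity.
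\end{example}

\subsection{The geometric phase}

Assume the hypotheses of \cite{TX2}. Thus $\hat G=G_0\times\mb C^*$ and $\chi(g,t)=t^r$, and on $Z$ the factor $\mb C^*$ acts through a central homomorphism $\iota_W:\mb C^*\to G_0$. There are no bubble trees. We have $Y=Y_0\times B\mb Z_r$ with $Y_0$ a manifold, and we now write $X\subset Y_0$ for the critical manifold. Let $\deg\sG$ be the Chern number of $TV$ on the vortex induced by $\iota_W$ \cite[Section 4.2]{TX2}.

\begin{cor}\label{geom}
In the geometric phase, $\M_\sG$ is the entire zero set of a smooth stably complex global Kuranishi chart, canonical up to bordism. For connected $\sG$ its dimension is
\[
(2-2g)\dim_{\mb C}X+2\deg\sG+\dim_{\mb R}\M_\Gamma .
\]
Let $2c$ be the complex codimension of $X$ in $Y_0$. Multiply the class of this chart in $H_*(X^n\times\M_\Gamma;\mb Q)$ by $((-1)^cr)^{1-g}$ for each connected component of genus $g$, and by $k_\sG$. The resulting classes satisfy Theorem \ref{main}(2)--(4), with $\eta$ the intersection form of $X$.
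\end{cor}

\begin{proof}
The formula $\varrho(t^r)=(\iota_W(t)^{-1},t)$ defines a $\mb C^*$-action on $V$ which fixes $Z$ and gives $W$ weight one. On the normal bundle of $X$, the Hessian of $W$ pairs weight $w$ perfectly with weight $1-w$. So this bundle is $N_0\oplus N_0^*$, where $N_0$ is the part of weight at most zero and has rank $c$. The weights add up to $c$.

The Morse--Bott lemma for $\re W$ gives a submanifold $L\supset X$ of a neighborhood $U$, with $\re W\le0$ on $L$. It retracts to $X$, its normal bundle is isomorphic to $N_0$, and $\{\re W>0\}\subset U\setminus L$ is a homotopy equivalence. Intersection with $L$ therefore identifies each of the $r$ copies of $Y_0$ in $\mc H_*$ with $H_{*-2c}(X)$.

Restrict $\mc K_\sG$ to the preimage of $L^n$. There $\re W_n\circ\ev\le0$, so the zero set is exactly $\M_\sG$. The dimension drops by $2cn$. The dimension formula now follows from
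\[
\dim_{\mb C} Y=\dim_{\mb C} X+2c,\qquad\langle c_1^{\hat G}(TV),\beta\rangle=\deg\sG+c(2g-2+n).
\]

In a fibre of $N_0\oplus N_0^*$, the positive subspace $\{(x,\bar x)\}$ and its image $\{(x,-\bar x)\}$ under $\zeta$ have intersection number $(-1)^c$. The diagonal of $B\mb Z_r$ has degree $r$. Hence $\eta$ is $(-1)^cr$ times the intersection form of $X$. The sum of $1-g$ over the connected components increases by one when an edge is cut, and is unchanged when an edge is contracted. So the stated normalization removes this factor.
\end{proof}

\end{document}
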